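\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mincut}{mincut}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\ex}{ex}

\title{Tree Sparsifiers and Maximum Flow under Edge Deletions\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{tree sparsifier} of quality $\alpha$ is a tree that approximates all cuts and flows of a graph within a factor of $\alpha$. For a static graph, such trees can be built in near-linear time, and they yield near-linear time algorithms for approximate maximum flow. Under edge deletions, the known algorithms for both tasks spend $\exp((\log n)^{\Omega(1)})$ amortized time per update on general graphs.

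We obtain polylogarithmic amortized time for both. In an undirected capacitated graph, we maintain a $(1+\eps)$-approximate minimum $s$--$t$ cut and maximum flow value through any sequence of deletions in total time $\tO(m/\eps^3)$. For $k$-commodity concurrent flow the total time is $\tO(mk/\eps^3)$. In a graph with unit capacities, we maintain a single tree flow-sparsifier of quality $(\log n)^{O(\log\log n)}$ in total time $\tO(m)$. All algorithms work against an adaptive adversary.

The main new object is a \emph{graded} tree sparsifier. It may undervalue some edges by a large factor, as long as the mean square of these factors is polylogarithmic. We show that such a tree can be maintained in near-linear time, and that it suffices for flow algorithms.
\end{abstract}

\section{Introduction}

Let $G=(V,E,c)$ be an undirected graph with $n$ vertices, $m$ edges and capacities $c$, and let $T$ be a capacitated tree whose leaves are the vertices of $G$. For $X\subseteq V$, write $\partial X$ for the set of edges of $G$ leaving $X$, and $\mincut_T(X)$ for the least capacity of a cut of $T$ separating $X$ from $V\setminus X$. The tree is a \emph{cut-sparsifier} of quality $\alpha$ if
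\[
c(\partial X)\le \mincut_T(X)\le \alpha\cdot c(\partial X)\qquad\text{for all }X\subseteq V.
\]
It is a \emph{flow-sparsifier} of quality $\alpha$ if every multi-commodity demand that is feasible in $G$ is feasible in $T$, and every demand that is feasible in $T$ can be routed in $G$ with congestion $\alpha$.

R\"acke~\cite{Rac02} showed that polylogarithmic quality is always attainable. Sherman~\cite{She13} showed how to turn the cuts of such a tree into a fast $(1+\eps)$-approximation algorithm for maximum flow. By the work of R\"acke, Shah and T\"aubig~\cite{RST14} and Peng~\cite{Pen16}, both the tree and the flow can be computed in $\tO(m)$ time.\footnote{$\tO(\cdot)$ hides factors polylogarithmic in $n$.} Agassy, Dorfman and Kaplan~\cite{ADK25a}, and independently Henzinger, M\"unk and R\"acke~\cite{HMR25}, improved the cut quality achievable in this time to $O(\log^2 n\log\log n)$.

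These running times have not carried over to graphs that change. Dynamic tree sparsifiers are based on the expander hierarchy of Goranci, R\"acke, Saranurak and Tan~\cite{GRST21}. Even when edges are only deleted, the known bounds on their quality and amortized update time are $\exp((\log n)^{1/2+o(1)})$~\cite{BCK24}. Van den Brand et al.~\cite{BCK24} use dynamic tree sparsifiers to maintain a $(1+\eps)$-approximate maximum flow value under deletions in total time $\eps^{-1}m\exp(O(\log^{3/4}m\log\log m))$. Their algorithm also handles directed graphs. To our knowledge, no near-linear bound was known for general undirected graphs.

Our first result is that, up to polylogarithmic factors and the dependence on $\eps$, a whole sequence of deletions costs as much as one static flow computation.

\begin{theorem}\label{thm:flow}
Let $G$ be an undirected graph with polynomially bounded integer capacities that undergoes edge deletions, and let $\eps\in(0,1)$. There are randomized algorithms that, with high probability and against an adaptive adversary, do the following.
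\begin{enumerate}
\item Given vertices $s,t$, maintain a $(1+\eps)$-approximate minimum $s$--$t$ cut and a $(1+\eps)$-approximation of the maximum flow value, in total time $\tO(m/\eps^3)$.
\item Given a $k$-commodity demand with polynomially bounded integer entries, maintain a $(1+\eps)$-approximation of its maximum concurrent flow value, in total time $\tO(mk/\eps^3)$.
\end{enumerate}
\end{theorem}

For three or more commodities we know of no earlier $(1+\eps)$-approximation with even subpolynomial update time. Our second result concerns the tree itself.

\begin{theorem}\label{thm:tree}
Let $G$ be an undirected multigraph with unit capacities that undergoes edge deletions, and let $2\le D\le m$. There is a randomized algorithm that, with high probability and against an adaptive adversary, explicitly maintains a tree cut- and flow-sparsifier of $G$ of depth $O(\log n)$ and quality
\[
(\log n)^{O\left(1+\log\frac{\log m}{\log D}\right)}
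\]
in total time $\tO(mD)$. In particular, it achieves quality $(\log n)^{O(\log\log n)}$ in total time $\tO(m)$, and quality $(\log n)^{O(\log(2/\delta))}$ in total time $\tO(m^{1+\delta})$ for $\delta\in(0,1]$.
\end{theorem}

Within its quality, this tree answers a maximum flow query for any pair of vertices in $O(\log n)$ time.

\subsection{Techniques}

\noindent\textbf{Graded Sparsifiers.}
An expander hierarchy loses a polylogarithmic factor each time it contracts its clusters, and the losses multiply. We charge the loss of a contraction only to the edges that survive it. Few edges survive many contractions, so the loss is polylogarithmic in mean square over the edges (Theorem~\ref{thm:graded}).

\smallskip
\noindent\textbf{A Hierarchy That Only Splits.}
Our clusters never merge, and we bound the number of edges that are \emph{ever} cut at each level. We run several copies of one decremental expander decomposition, each of which sees the cuts made by the others as deletions and as added vertex measure. Nested clusters with well-connected boundaries come out of this feedback without a separate refinement step.

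\smallskip
\noindent\textbf{Descent Along the Cuts of the Tree.}
We represent a flow by vertex potentials and decrease a convex function by shifting one cluster at a time. Deletions never increase this function and splits leave it unchanged, so one bound on the total descent pays for the whole update sequence. An edge that the tree undervalues by a factor $g$ is smoothed $g^2$ times more. This is why a mean-square guarantee is enough.

\subsection{Further Background}

Like~\cite{ADK25a}, we build on a static ``balanced cut or expander'' procedure~\cite{SW19,ADK25b}. It is our only algorithmic black box and our only use of randomness. Contracting expanders with well-connected boundaries is the idea of~\cite{GRST21}. Decremental expander decompositions that only make sparse cuts, using a pruned expander as a witness, are due to Hua et al.~\cite{HKPW23} and Sulser and Probst Gutenberg~\cite{SP24}. Section~\ref{sec:level} follows their approach. We give a full proof because we also need node splits and a growing measure.

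The closest earlier work is~\cite{BCK24}. It replaces capacities by parallel edges, observes that dual solutions survive deletions, and updates potentials along the cuts of a dynamic tree. We use all three ideas, but we avoid its interior point method, which needs a fully dynamic tree. Our descent is a version of Sherman's method~\cite{She13}; see also its local form~\cite{LS25} and the cut toggling of~\cite{HJPW23}. Wice~\cite{Wic26} recently used the cuts of a static tree as coordinates in a near-linear time algorithm for static minimum-cost flow. Settling for a bound on average over the edges is modeled on low-stretch trees~\cite{AKPW95}. Doubly exponential scales, which we use for Theorem~\ref{thm:tree}, appear in work on distances~\cite{ASZ20,FNP23}.

\subsection{Related Work}

The optimal quality of a static tree cut-sparsifier is $\Theta(\log n)$~\cite{Haj26}. For fully dynamic capacitated graphs, Goranci et al.~\cite{GHKMZ26} maintain a collection of tree-like graphs that preserves each fixed cut within $(\log n)^{O(1/\delta)}$, in amortized time $n^{\delta}$. Theorem~\ref{thm:tree} covers a narrower setting, but it gives one tree for all cuts and an exponent logarithmic in $1/\delta$. Under insertions, approximate maximum flow can be maintained in subpolynomial amortized time~\cite{BCK24b}, and in polylogarithmic amortized time when the graph is unweighted and dense~\cite{GHRS25}.

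\section{Overview of Our Results and Techniques}

\subsection{Preliminaries}

Graphs may have parallel edges but no loops. Capacities are integers in $[1,U]$. We assume that $m,k,U\le\poly(n)$, that $n$ is sufficiently large, and that $G$ initially has no isolated vertex. Logarithms are to base $2$. Arithmetic operations on reals, including $\exp$, have unit cost.

The symbol $\partial X$ always refers to the current graph, and $\partial_H X$ is the same notion in another graph $H$. In contrast, $m$ and $\deg(v)$ count the edges of the \emph{initial} graph $G$. For an edge set $F$, $\deg_F(v)$ is the number of edges of $F$ at $v$. Functions on vertices or edges are extended to sets by summation, and $\deg(X)$ is the \emph{volume} of $X$.

A \emph{$k$-commodity demand} is a map $d:V\to\RR^k$ with $d(V)=0$. Orient the edges arbitrarily. A flow $f:E\to\RR^k$ \emph{routes} $d$ if its net outflow at every vertex $v$ is $d(v)$. Its \emph{congestion} is $\max_e\|f_e\|_1/c_e$. The \emph{maximum concurrent flow value} $\opt(d)$ is the largest $F$ such that $Fd$ can be routed with congestion $1$.

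\begin{definition}[Hierarchy]
A \emph{hierarchy} of $G$ is a sequence $P_0,\dots,P_L$ of partitions of $V$ into \emph{clusters}. The partition $P_0$ consists of singletons, each partition refines the next, and no edge leaves a cluster of $P_L$. Equal sets at different levels count as different clusters.

For edge weights $u>0$, the tree $T_u$ joins each cluster $S$ to the cluster containing it at the next level, or to an extra root if $S\in P_L$, by an edge of capacity $u(\partial S)$. We call $T_u$ \emph{$\alpha$-sound} if $\mincut_{T_u}(X)\le\alpha\cdot c(\partial X)$ for all $X\subseteq V$.
\end{definition}

Sending $u_e$ units along the tree path between the ends of each edge $e$ respects the capacities of $T_u$. Hence $u(\partial X)\le\mincut_{T_u}(X)$ always holds. A demand $d$ is feasible in $T_u$ exactly when $\|d(S)\|_1\le u(\partial S)$ for every cluster $S$.

\begin{fact}\label{fact:route}
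If $T_u$ is $\alpha$-sound, then every demand that is feasible in $T_u$ can be routed in $G$ with congestion $O(\alpha\log n)$.
\end{fact}

\begin{proof}
Decompose the routing in $T_u$ into paths between leaves. This gives pairwise demands, of which at most $\mincut_{T_u}(X)\le\alpha\, c(\partial X)$ cross any cut $X$. By the flow-cut gap theorem~\cite{LLR95,AR98}, pairwise demands that exceed no cut capacity can be routed with congestion $O(\log n)$.
\end{proof}

In particular, an $\alpha$-sound tree $T_c$ is a cut-sparsifier of quality $\alpha$ and a flow-sparsifier of quality $O(\alpha\log n)$.

\subsection{Our Contribution}

Theorem~\ref{thm:flow} rests on the following result.

\begin{theorem}[Graded Sparsifier]\label{thm:graded}
Let $G$ be a capacitated graph that undergoes edge deletions. In total time $\tO(m)$ we can explicitly maintain a hierarchy with $L=O(\log n)$ and weights $0<u_e\le c_e$ such that, with high probability and against an adaptive adversary:
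\begin{enumerate}
\item The partitions change only by splitting clusters. Each $u_e$ only decreases, and it does so $O(\log n)$ times.
\item After every deletion, $T_u$ is $\polylog(n)$-sound.
\item After every deletion, $\sum_e(c_e/u_e)^2\le W$, for a known $W=\tO(m)$.
\end{enumerate}
\end{theorem}

Our results have the following limits. We do not handle insertions. We do not reach polylogarithmic worst-case quality in near-linear time. Finally, the flow that we store obeys the capacities but is not exactly conserved; the demand it leaves over can be routed with congestion $\eps$.

\subsection{Paying for Contractions}

The hierarchy is a stack of \emph{blocks}. A block works in the graph obtained by contracting the top clusters of the block below it. Suppose this graph has $M$ edges over its lifetime. A block of $r$ levels then takes time $\tO(2^{4r}M)$, apart from bookkeeping, and passes only $M/2^r$ edges upward. It loses a factor $\Gamma=\polylog(n)$ that does not depend on $r$.

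For Theorem~\ref{thm:tree} we use few blocks. After $b$ levels only $m/2^b$ edges remain, so the next block can afford about $b/4$ levels. Thus $O(\log\log n)$ blocks suffice.

For Theorem~\ref{thm:graded} we use many short blocks, with $2^r$ about $\Gamma^3$, and divide the weight of an edge by $\Gamma$ whenever it survives a block. With unit capacities, at most $m/\Gamma^{3a}$ edges lose a factor $\Gamma^a$, so the squared losses sum to $O(m)$. With general capacities, an edge starts to lose only when the hierarchy nears the scale of its capacity.

Section~\ref{sec:prelim} gives two tools. Section~\ref{sec:level} maintains one level, Section~\ref{sec:hierarchy} proves Theorems~\ref{thm:tree} and~\ref{thm:graded}, and Section~\ref{sec:flow} proves Theorem~\ref{thm:flow}.

\section{Additional Preliminaries}\label{sec:prelim}

We call the vertices of auxiliary unweighted multigraphs \emph{nodes}. A \emph{measure} assigns a nonnegative integer to each node.

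\subsection{Expansion}

A multigraph $H$ is a \emph{$\theta$-expander} for a measure $\mu$ if $|\partial_H X|\ge\theta\min(\mu(X),\mu(V(H)\setminus X))$ for every set $X$ of nodes. The next theorem restates \cite[Theorem 5.2]{ADK25b}; see also \cite[Section 3.3]{ADK25a}. For our measures it also follows from the cut-matching and trimming steps of~\cite{SW19}, after adding self-loops.

\begin{theorem}[Balanced Cut or Expander]\label{thm:static}
There is $\rho=\polylog(n)$, $\rho\ge2$, with the following property. Let $H$ have a measure $\mu\ge\max(1,\deg_H)$ of total value $\mu^*\le\poly(n)$, and let $1/\poly(n)\le\theta<1$. In randomized time $\tO(\mu^*/\theta)$ we can find a possibly empty set $Z$ with $\mu(Z)\le\mu^*/2$ and $|\partial_H Z|\le\rho\theta\mu(Z)$. With high probability in $n$, either $\mu(Z)\ge\mu^*/\rho$ or $H-Z$ is a $\theta$-expander for $\mu$.\footnote{If $H$ is much smaller than $n$, the error probability is reduced by repetition. Take $O(\log n)$ outputs. Sparsity and balance can be checked directly. Accept an unbalanced output if $O(\log n)$ further runs on $H-Z$ with parameter $\theta/(2\rho)$ all return the empty set. After rescaling $\theta$, this changes $\rho$ by a polylogarithmic factor.}
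\end{theorem}

We call this procedure polynomially many times, each time with fresh random bits. So all calls succeed with high probability, even if the deletions depend on the entire past of the algorithm. We assume from now on that they do.

\subsection{Trimming}

The following lemma is a variant of push-relabel trimming~\cite{SW19,SP24} in which heights move in both directions.

\begin{lemma}[Trimming]\label{lem:trim}
Let $0<\theta<1$. Let $J$ be a multigraph with a measure $\nu\ge\max(1,\deg_J)$ of total value at most $\poly(n)$, and with real supplies $\sigma\ge0$ on its nodes. All of these may be updated, starting from the empty graph. We can support a query that either
\begin{enumerate}
\item certifies that $\sigma(X)\le|\partial_J X|+\theta\nu(X)$ for all $X$, or
\item returns a nonempty \emph{violator} $Z$, meaning that $\sigma(Z)\ge|\partial_J Z|+\frac{\theta}{4}\nu(Z)$.
\end{enumerate}
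Let $\Lambda$ be the number of updates plus the total absolute change in $\nu$ and $\sigma$. The total time is $\tO(\Lambda/\theta^3)$, plus $\tO(1)$ per query and $\tO(\nu(Z))$ per violator.
\end{lemma}

\begin{proof}
Let $N=\lceil8/\theta\rceil$. Choose $q=O(\theta^{-1}\log n)$ so that $(1+\theta/4)^{q-1}$ always exceeds the total measure, and let $h=qN$. Each node has a height $x_v\in\{0,\dots,h\}$, initially $0$. An edge $vw$ carries $\min(1,|x_v-x_w|/N)$ units of flow from its higher end to its lower end. Let $\ex(v)$ be $\sigma(v)$ minus the net outflow of $v$. On a query, apply the following moves until neither is possible.
\begin{itemize}
\item If $x_v<h$ and $\ex(v)>\theta\nu(v)$, increase $x_v$ by $1$.
\item If $x_v>0$ and $\ex(v)<\theta\nu(v)/2$, decrease $x_v$ by $1$.
\end{itemize}

To bound the time, consider
\[
\Phi=\sum_{vw\in E(J)}\int_0^{|x_v-x_w|}\min(1,z/N)\,dz+\sum_v\Big(\tfrac34\theta\nu(v)x_v+\sigma(v)(h-x_v)\Big)\ \ge 0.
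\]
The updates increase $\Phi$ by $O(h\Lambda)$ in total. We have $\partial\Phi/\partial x_v=\frac34\theta\nu(v)-\ex(v)$. During a move at $v$, the excess of $v$ changes by at most $\deg_J(v)/N\le\theta\nu(v)/8$. So the move decreases $\Phi$ by at least $\theta\nu(v)/8$, and it takes time $\tO(\nu(v))$. All moves together take time $\tO(h\Lambda/\theta)=\tO(\Lambda/\theta^3)$.

Suppose no move is possible. If no node has height $h$, then $\ex\le\theta\nu$ everywhere, and summing over $X$ gives the first outcome.

Otherwise let $Z_i=\{v:x_v>h-iN\}$ for $1\le i\le q$. These sets are nonempty. By the choice of $q$ there is a least $i<q$ with $\nu(Z_{i+1})\le(1+\theta/4)\nu(Z_i)$. We find $Z=Z_i$ in time $\tO(\nu(Z))$ by keeping the nodes sorted by height. Every edge of $\partial_J Z$ carries flow outward. It carries a full unit unless it ends in $Z_{i+1}\setminus Z$, and at most $\frac\theta4\nu(Z)$ edges end there. All nodes of $Z$ have positive height, so $\ex(Z)\ge\frac\theta2\nu(Z)$. Hence $\sigma(Z)\ge\frac\theta2\nu(Z)+|\partial_J Z|-\frac\theta4\nu(Z)$.
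\end{proof}

\section{Maintaining One Level}\label{sec:level}

Let $H$ be a multigraph on at most $n$ nodes, with a measure $\mu$ that satisfies $\mu\ge\deg_H$ at all times. We allow three updates: deleting an edge, increasing the measure of a node, and \emph{splitting} a node. A split divides the measure and the edges of the node between two halves, and it may add new edges between the halves.

\begin{theorem}\label{thm:level}
There is $\lambda=\polylog(n)$ with the following property. Suppose that the total measure, and the number of edges that have ever been in $H$, stay at most $M\le\poly(n)$. Given $1/\poly(n)\le\phi\le1/\lambda$, we can maintain a partition of the nodes into clusters such that:
\begin{enumerate}
\item The halves of a split node start in the cluster of that node. Otherwise the partition changes only by splitting clusters.
\item After every update, $H[C]$ is connected and is a $\phi$-expander for $\mu$, for every cluster $C$.
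\item At most $\lambda\phi M$ edges are ever \emph{cut}, that is, ever join two different clusters.
\end{enumerate}
The total time is $\tO(n+M/\phi^4)$, in addition to the time for applying the updates to $H$.
\end{theorem}

\begin{proof}
Let $\lambda\ge9\rho(\log M+2)$ and $\theta=9\phi$. Nodes of measure zero are isolated. We make each of them a singleton cluster as soon as it appears, and ignore it until it receives measure. The remaining nodes initially form one cluster.

\paragraph{Phases.}
Each cluster $C$ goes through phases. To \emph{detach} $Z\subseteq C$ is to remove it from $C$ and make it a new cluster, which starts its own phase. The \emph{activity} $A$ of a phase starts at $0$. It grows by $1$ when an edge of $H[C]$ is deleted, by the amount of any measure increase in $C$, by the measure of the lighter half when a node of $C$ is split, and by $\mu(Z)$ when $Z$ is detached. Let $\mu^*$ be the value of $\mu(C)$ at the start of the phase. As soon as
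\[
A\ge\theta\mu^*/(300\rho),
\]
we discard the data of the phase and start a new phase on $C$.

A phase begins by applying Theorem~\ref{thm:static} to $H[C]$ and detaching the set $Z$, if it is nonempty. If $\mu(Z)\ge\mu^*/\rho$, this ends the phase. If the phase goes on, we record a snapshot $C_0=C$, $J=H[C_0]$, $\mu_0=\mu$. The graph $J$ is a $\theta$-expander for $\mu_0$. During the phase, the heavier half of a split node keeps the identity of that node. We run two instances of Lemma~\ref{lem:trim}, and after each update we query them until both certify or the phase ends.

\paragraph{The core.}
Call an edge of $J$ \emph{destroyed} once it is deleted from $H[C]$, passed to the lighter half of a node of $C$, or cut by a detachment from $C$. Since $\mu\ge\deg_H$, at most $A$ edges are destroyed. We maintain a \emph{core} $K\subseteq C_0$, initially $C_0$. Let $J'$ consist of the edges of $J[K]$ that are not destroyed. The first instance runs on $J'$ with measure $\mu_0$, supplies $\sigma=\deg_J-\deg_{J'}$ and parameter $\theta/2$. Its violators are removed from $K$, but not from $C$.

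Removing a violator $Y$ changes $\sigma(K)$ by $|\partial_{J'}Y|-\sigma(Y)\le-\frac\theta8\mu_0(Y)$. Destroying an edge increases $\sigma(K)$ by at most $2$. Therefore
\begin{equation}\label{eq:pruned}
\mu_0(C_0\setminus K)\le16A/\theta .
\end{equation}
Suppose the instance certifies, and let $Y\subseteq K$ have $\mu_0(Y)\le\mu_0(C_0)/2$. Then
\[
\theta\mu_0(Y)\le|\partial_J Y|\le|\partial_{J'}Y|+\sigma(Y)\le2|\partial_{J'}Y|+\tfrac\theta2\mu_0(Y),
\]
and so
\begin{equation}\label{eq:core}
\mu_0(Y)\le4|\partial_{J'}Y|/\theta .
\end{equation}

\paragraph{Linking the cluster to its core.}
Let $\kappa=\min(\mu,\mu_0)$ on $C\cap K$ and $\kappa=0$ on $C\setminus K$, and let $w=\mu-\kappa$. Measure increases and node splits add at most $A$ to $w(C)$, and removals from the core add at most $\mu_0(C_0\setminus K)$. By~\eqref{eq:pruned}, $w(C)\le17A/\theta$.

The second instance runs on $H[C]$ with measure $\mu$, supplies $2\theta w$ and parameter $\theta$. Its violators are detached. A violator satisfies $2\theta w(Z)\ge|\partial_{H[C]}Z|+\frac\theta4\mu(Z)$. Hence
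\[
|\partial_{H[C]}Z|\le2\theta\mu(Z)
\qquad\text{and}\qquad
\mu(Z)\le8w(C)\le136A/\theta<0.46\mu^* .
\]
Also $\mu(C)\ge\mu^*-A>0.99\mu^*$. So every detached set, including the one at the start of a phase, satisfies
\begin{equation}\label{eq:sparse}
\mu(Z)\le\mu(C)/2\qquad\text{and}\qquad|\partial_{H[C]}Z|\le\rho\theta\mu(Z).
\end{equation}

\paragraph{Expansion.}
Suppose both instances certify, and consider a cut of $C$. One of its sides, say $X$, has $\mu_0(X\cap K)\le\mu_0(C_0)/2$. An edge of $J'$ with one end in $C$ has both ends in $C$, so $\partial_{J'}(X\cap K)\subseteq\partial_{H[C]}X$. By~\eqref{eq:core}, $\kappa(X)\le4|\partial_{H[C]}X|/\theta$. The second certificate reads $2\theta w(X)\le|\partial_{H[C]}X|+\theta(w(X)+\kappa(X))$. Therefore
\[
\mu(X)=w(X)+\kappa(X)\le|\partial_{H[C]}X|/\theta+2\kappa(X)\le9|\partial_{H[C]}X|/\theta .
\]
Thus $H[C]$ is a $\phi$-expander. It is connected because its nodes have positive measure.

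\paragraph{Cut edges and running time.}
Consider $\sum_C\mu(C)\log\mu(C)$. Each unit of measure, initial or added, contributes at most $\log M+2$ to it. By~\eqref{eq:sparse}, detaching $Z$ decreases it by at least $\mu(Z)$. So the detached sets have total measure at most $M(\log M+2)$. By~\eqref{eq:sparse} again, at most $\rho\theta M(\log M+2)\le\lambda\phi M$ edges are cut.

The same argument with $\sum_v\mu(v)\log\mu(v)$ bounds the total measure of the lighter halves of split nodes. So the total activity of all phases is $\tO(M)$. The values $\mu^*$ therefore sum to $\tO(M/\theta)$ over the finished phases, and to at most $2M$ over the unfinished ones.

We pass a node split to the trimming instances by deleting and reinserting the edges of the lighter half. The event that ends a phase is not passed on. So both instances have $\Lambda=O(\mu^*)$, and their violators have total measure $O(\mu^*)$. A phase thus takes time $\tO(\mu^*/\theta^3)$, and the time bound follows.
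\end{proof}

\section{The Hierarchy}\label{sec:hierarchy}

\subsection{A Block of Levels}

The input to a block is a \emph{base partition} $P_0$ of $V$, which changes only by splits, and a multigraph $H$ whose nodes are the parts of $P_0$. Each edge of $H$ has fixed endpoints in $V$. Edges may be deleted, and new edges appear only between the two halves of a part when it is split. Let $F_0$ be the set of edges that have been in $H$ so far, including deleted ones.

\begin{lemma}\label{lem:block}
Let $r=O(\log n)$ and $1\le M\le\poly(n)$. Suppose that $|F_0|\le M$ at all times, and let $\omega$ be a fixed measure on $V$ with $\omega(V)\le2M$. In total time $\tO(m+2^{4r}M)$ we can maintain partitions $P_1,\dots,P_r$ of $V$ that change only by splits, and growing edge sets $F_0\supseteq F_1\supseteq\dots\supseteq F_r$, such that after every update:
\begin{enumerate}
\item For $1\le j\le r$, the partition $P_{j-1}$ refines $P_j$, every edge of $H$ between different clusters of $P_j$ lies in $F_j$, and $|F_j|\le M/2^j$.
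\item For every union $X_0$ of parts of $P_0$ there are sets $X_1,\dots,X_r$, where $X_j$ is a union of clusters of $P_j$, such that
\[
\big(2^{-r}\omega+\deg_{F_{j-1}}\big)(X_{j-1}\triangle X_j)\le32\lambda\,|\partial_H X_0|\qquad(1\le j\le r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We run $r$ instances of Theorem~\ref{thm:level}, and let $P_j$ be the partition of instance $j$. Let $F_j$ be the set of edges that have been cut by one of the instances $j,\dots,r$, and let $F_{r+1}=\emptyset$. Instance $j$ runs on $H-F_{j+1}$ with
\[
\mu_j=\omega+\deg_{F_0}+2^j\deg_{F_{j-1}},\qquad\phi_j=2^{-j}/(16\lambda).
\]
The measure of a node is the sum over its vertices. When a part is split, we first add the measure due to the new edges and then split the node. When an instance cuts an edge, we queue the resulting deletions and measure increases. We process the queue until it is empty.

As long as $|F_j|\le M/2^j$ for all $j$, each $\mu_j$ has total value at most $2M+2M+4M=8M$. As long as instance $j$ has received at most $8M$ measure, it has cut at most $8\lambda\phi_jM=M/2^{j+1}$ edges. Summing over the instances $j,\dots,r$ gives $|F_j|\le M/2^j$. So neither bound can be the first to fail, and both always hold. In particular the queue empties, and the instances take total time $\tO(n+2^{4r}M)$.

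An edge of $H$ between different clusters of $P_j$ either lies in $F_{j+1}$ or was cut by instance $j$. In both cases it lies in $F_j$. For $j\ge2$ the clusters of $P_{j-1}$ are connected in $H-F_j$, so $P_{j-1}$ refines $P_j$. For $j=1$ this holds by construction. This proves the first item.

For the second item, let $X_j$ be the union of the clusters of $P_j$ in which $X_0$ has more than half of the measure $\mu_j$. Put $\pi_j=2^{-j}\mu_j$. Summing the expansion guarantee over the clusters of $P_j$ gives
\[
\pi_j(X_0\triangle X_j)\le16\lambda|\partial_H X_0|.
\]
For $j\ge2$ we have $\pi_j\le\pi_{j-1}$ pointwise. So $\pi_j(X_{j-1}\triangle X_j)\le32\lambda|\partial_H X_0|$ for all $j\ge1$. Finally, $\pi_j\ge2^{-r}\omega+\deg_{F_{j-1}}$.

To apply a split of $P_0$ to $H$, or to record a split of $P_j$ as a partition of $V$, we scan the side of smaller volume and its incident edges. At each level, a vertex lies on that side $O(\log m)$ times. This takes total time $\tO(m+M)$.
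\end{proof}

\subsection{Stacking Blocks}

Let $\Gamma$ be the least power of two with $\Gamma\ge32\lambda\log^2n$. A \emph{schedule} consists of a number $B$ of blocks and a bit $\beta\in\{0,1\}$, together with a height $r_t$, a size bound $M_t$, a unit $\tau_t>0$ and fixed edge weights $u_t>0$ for each $t$. We require $c=u_0\ge u_1\ge\cdots$. Define
\[
n_t(e)=\lfloor u_t(e)/\tau_t\rfloor,\qquad\bar u_t(e)=\tau_t\,(n_t(e)+\beta).
\]

The base partition of block $0$ consists of singletons. The base partition of block $t+1$ is the top partition of block $t$. For $0\le t\le B$, let $E_t$ be the set of edges of $G$ that, at some time before their deletion, have joined different parts of the $t$-th base partition.

Block $t<B$ runs Lemma~\ref{lem:block} with $r=r_t$, $M=M_t$ and $\omega=\beta2^{r_t}\deg$. Its multigraph $H_t$ has $n_t(e)$ copies of each undeleted edge $e\in E_t$. After a deletion we update the blocks from bottom to top. All copies of an edge of $E_{t+1}$ lie in the set $F_{r_t}$ of block $t$. So, whenever block $t$ meets the hypotheses of Lemma~\ref{lem:block},
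\begin{equation}\label{eq:shrink}
n_t(E_{t+1})\le M_t/2^{r_t}.
\end{equation}

Number the partitions of all blocks consecutively as $P_0,\dots,P_L$, where $L=\sum_{t<B}r_t$. Set $u_e=u_t(e)$ for the largest $t$ with $e\in E_t$. The scans of smaller sides also update the sets $E_t$, and the parent pointers and capacities of the tree. The total time is
\begin{equation}\label{eq:time}
\sum_{t<B}\tO(m+2^{4r_t}M_t).
\end{equation}

\begin{lemma}\label{lem:stack}
Suppose that at all times and for all $t<B$:
\begin{enumerate}
\item[(a)] $\bar u_t\ge u_t$ and $\bar u_t\ge\Gamma u_{t+1}$;
\item[(b)] $n_t(E_t)\le M_t$ and $\beta2^{r_t}m\le M_t$;
\item[(c)] $E_B=\emptyset$ and $L\le\log^2n$.
\end{enumerate}
Then after every deletion $P_0,\dots,P_L$ is a hierarchy and $T_u$ is $3\Gamma$-sound.
\end{lemma}

\begin{proof}
By (b), Lemma~\ref{lem:block} applies to every block. By (c), the partitions form a hierarchy.

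Fix $X\subseteq V$. Apply the second item of Lemma~\ref{lem:block} to the blocks in turn, using the last set of each block as the first set of the next. This gives sets $X=X_0,X_1,\dots,X_L$. Let $\mathcal D_j$ be the family of clusters of $P_{j-1}$ whose union is $X_{j-1}\triangle X_j$. Let $Y_t$ be the set that enters block $t$, and put $z_t=u_t(\partial Y_t)$. Then $z_0=c(\partial X)$ and $\tau_t|\partial_{H_t}Y_t|\le z_t$.

Let $j$ be a level produced by block $t$, and let $S\in\mathcal D_j$. An edge $e\in\partial S$ contributes $n_t(e)+\beta$, at its end in $S$, to the measure in the second item of Lemma~\ref{lem:block}. Multiplying that item by $\tau_t$ gives
\begin{equation}\label{eq:flip}
\sum_{S\in\mathcal D_j}\bar u_t(\partial S)\le32\lambda z_t .
\end{equation}

Now let $e\in\partial Y_{t+1}\setminus\partial Y_t$. One end of $e$ changes sides within block $t$, so it lies in some $S\in\mathcal D_j$ of this block. The ends of $e$ lie in different top clusters of the block, so $e\in\partial S$. By (a) and~\eqref{eq:flip},
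\[
z_{t+1}\le z_t+32\lambda r_tz_t/\Gamma .
\]
Hence $z_t\le\exp(32\lambda L/\Gamma)\,z_0\le3c(\partial X)$ for all $t$.

Finally, place a cluster $S\in P_j$ on the side of $X$ exactly when $S\subseteq X_j$. Apart from edges of capacity zero at the root, this cuts exactly the tree edges above the clusters of the families $\mathcal D_j$. On $E_t$ we have $u\le u_t\le\bar u_t$. By~\eqref{eq:flip}, the cut has capacity at most $96\lambda L\,c(\partial X)\le3\Gamma c(\partial X)$.
\end{proof}

\subsection{Two Schedules}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Let $\beta=0$ and $u_t\equiv\tau_t=\Gamma^{-t}$. Then $n_t\equiv1$, and (a) holds. Starting from $b_0=0$, set
\[
M_t=m/2^{b_t},\qquad r_t=1+\lfloor(b_t+\log D)/4\rfloor,\qquad b_{t+1}=b_t+r_t .
\]
Let $B$ be the first index with $2^{b_B}>m$. By~\eqref{eq:shrink} and induction, $|E_t|\le M_t$ for all $t\le B$. This gives (b) and $E_B=\emptyset$. Also $L=b_B=O(\log n)$, so (c) holds.

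We have $2^{4r_t}M_t\le16mD$, so the time~\eqref{eq:time} is $\tO(mD)$. The quantity $b_t+\log D$ grows by a factor of at least $5/4$ per block, so $B=O(1+\log(\log m/\log D))$. Since $c\le\Gamma^{B-1}u$, Lemma~\ref{lem:stack} shows that $T_c$ is $3\Gamma^B$-sound. Fact~\ref{fact:route} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graded}]
Let $\beta=1$ and $\tau_t=U/\Gamma^{3t}$. All blocks have the same height $r$, given by $2^r=2\Gamma^3$, and the same size bound $M=2^rm$. Starting from $u_0=c$, set
\[
u_{t+1}(e)=\begin{cases}u_t(e)/\Gamma&\text{if }c_e>\tau_t/\Gamma,\\ u_t(e)&\text{otherwise.}\end{cases}
\]
Condition (a) follows from $\bar u_t\ge\max(u_t,\tau_t)$.

For (b), we have $n_0(E_0)\le m$. By~\eqref{eq:shrink} and induction,
\[
n_{t+1}(E_{t+1})\le\frac{u_t(E_{t+1})}{\tau_{t+1}}\le\Gamma^3\big(n_t(E_{t+1})+m\big)\le2\Gamma^3m=M .
\]
For (c), let $B$ be the least integer with $\Gamma^{2B}\ge(M+1)U$. Every edge has $u_B(e)/\tau_B\ge\Gamma^{2B}/U\ge M+1$, so the bound $n_B(E_B)\le M$ forces $E_B=\emptyset$. Moreover $L=Br=O(\log n)$. The time~\eqref{eq:time} is $\tO(m)$. The first item of the theorem holds by construction, and the second follows from Lemma~\ref{lem:stack}.

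For the third item, let $t$ be the largest index with $e\in E_t$, and write $c_e/u_e=\Gamma^a$. Suppose that $a\ge1$. The weight of $e$ was divided at $a$ indices below $t$, and the first of them is at most $t-a$. So $c_e>\tau_{t-a}/\Gamma=\Gamma^{3a-1}\tau_t$, which gives $n_t(e)\ge\Gamma^{2a-1}$. Thus $(c_e/u_e)^2\le\Gamma n_t(e)$, and
\[
\sum_e(c_e/u_e)^2\le m+\Gamma\sum_{t<B}n_t(E_t)\le m+\Gamma BM=\tO(m).\qedhere
\]
\end{proof}

\section{Maintaining Flows}\label{sec:flow}

Throughout this section we run the algorithm of Theorem~\ref{thm:graded}. For $x:V\to\RR^k$ and an edge $e$ oriented from $v$ to $w$, write $\Delta_ex=x_v-x_w$. Call $x$ an \emph{obstruction} for a demand $d$ if
\[
\sum_e c_e\|\Delta_ex\|_\infty<\langle d,x\rangle .
\]
If $f$ routes $d$, then $\langle d,x\rangle=\sum_e\langle f_e,\Delta_ex\rangle$. So an obstruction shows that $d$ cannot be routed with congestion $1$, now or after further deletions.

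\begin{lemma}\label{lem:descent}
Given a $k$-commodity demand $d$ and $\eps\in(0,1)$, there is a procedure that can be started at any time and that processes deletions until it halts with an obstruction for $d$. Until then, initially and after each deletion, it holds a flow $\tilde f$ of congestion at most $1$ such that the part of $d$ not routed by $\tilde f$ can be routed with congestion $\eps$. Its total time is $\tO(mk/\eps^2)$.
\end{lemma}

We first derive the main theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $d\ne0$ be the given integer demand. Then $\opt(d)\le mU$, and either $\opt(d)=0$ or $\opt(d)\ge1/\|d\|_1$. Put $\eps'=\eps/3$ and $F_i=mU(1+\eps')^{-i}$. For $i=1,2,\dots$ in turn, run Lemma~\ref{lem:descent} on $F_id$ with accuracy $\eps'$, starting each run when the previous one halts. Whenever run $i$ waits for a deletion,
\[
F_i/(1+\eps')\le\opt(d)\le F_{i-1}.
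\]
We report $F_{i-1}$, which is at most $(1+\eps)\opt(d)$. Once a run with $F_i<1/\|d\|_1$ halts, we report $0$. There are $O(\eps^{-1}\log n)$ runs, so the total time is $\tO(mk/\eps^3)$.

For the first item take $k=1$ and $d=\mathbf 1_s-\mathbf 1_t$, and start with the cut $\{s\}$. An obstruction for $F_id$ satisfies $\sum_ec_e|\Delta_ex|<F_i(x_s-x_t)$. By averaging over $z\in[x_t,x_s)$, one of the $s$--$t$ cuts $\{v:x_v>z\}$ has capacity below $F_i$. We find it in time $\tO(m)$ and keep it until the next run halts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
By Fact~\ref{fact:route} there is $\eta=\eps/\polylog(n)$ such that every demand $g$ with $\|g(S)\|_1\le2\eta\,u(\partial S)$ for all clusters $S$ can be routed with congestion $\eps$.

\paragraph{The objective.}
For $y\in\RR^k$ let $\psi(y)=\ln\big(\frac1k\sum_i\cosh y_i\big)$. This soft maximum is convex and nonnegative, with $\psi(0)=0$. It has the standard properties
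\[
\psi(y)\ge\|y\|_\infty-\ln(2k),\qquad\|\nabla\psi(y)\|_1\le1,\qquad\|\nabla\psi(y)-\nabla\psi(y')\|_1\le\|y-y'\|_\infty .
\]
Let $p_e=(c_e/u_e)^2$, and define
\[
\Psi(x)=\sum_e p_e\,\psi\!\left(\frac{c_e\Delta_ex}{p_e}\right)-\langle d,x\rangle,
\qquad
f_e(x)=c_e\nabla\psi\!\left(\frac{c_e\Delta_ex}{p_e}\right).
\]
The flow $f(x)$ has congestion at most $1$. Let $g$ be $d$ minus the net outflow of $f(x)$. Then $\nabla\Psi(x)=-g$. By the choice of $p_e$,
\begin{equation}\label{eq:lip}
\|f_e(x)-f_e(x')\|_1\le u_e^2\,\|\Delta_ex-\Delta_ex'\|_\infty .
\end{equation}
Since $\sum_ep_e\le W$, any $x$ with $\Psi(x)<-W\ln(2k)$ is an obstruction.

We start at $x=0$, where $\Psi=0$. No change in the graph or the hierarchy increases $\Psi(x)$. A deletion removes a nonnegative term. A split has no effect. A decrease of $u_e$ increases $p_e$, and $p\,\psi(y/p)$ is nonincreasing in $p$ because $\psi$ is convex and $\psi(0)=0$.

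\paragraph{The data structure.}
Each cluster $S$ stores a vector $y_S\in\RR^k$, and $x_v=\sum_{S\ni v}y_S$. Each edge stores $\tilde f_e$, the value of $f_e(x)$ when the edge was last \emph{refreshed}. Let $\tilde g$ be $d$ minus the net outflow of $\tilde f$. A cluster $S$ also stores $\tilde g(S)$, $u(\partial S)$, a real-valued \emph{clock}, and a heap with one \emph{alarm} for each edge of $\partial S$.

An edge $e$ leaves at most $2L$ clusters. To refresh $e$, we recompute $\tilde f_e$ and update the sums of these clusters. In each of them we set the alarm of $e$ to the current clock value plus $\eta/(2Lu_e)$. This takes time $\tO(k)$. At the start we refresh every edge.

When an edge is deleted, we remove its flow, weight and alarms. When $u_e$ changes, we refresh $e$. When a cluster $S$ splits, the side of larger volume keeps the record of $S$, and the other side gets a new record with the same vector $y_S$. This leaves $x$ unchanged. We scan the smaller side to correct the sums and heaps, and refresh all its incident edges. By the first item of Theorem~\ref{thm:graded}, all these operations take total time $\tO(mk)$.

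\paragraph{Moves.}
Call a cluster $S$ \emph{overloaded} if $\|\tilde g(S)\|_1>2\eta\,u(\partial S)$. We keep a list of the overloaded clusters. If the list is empty, then $\tilde f$ is as required, by the choice of $\eta$, and we wait for the next deletion.

Otherwise take an overloaded cluster $S$, and let $\xi\in\{-1,1\}^k$ be the sign vector of $\tilde g(S)$. If $\partial S=\emptyset$, then $\tilde g(S)=d(S)\ne0$, and we halt with the obstruction that equals $\xi$ on $S$ and $0$ elsewhere. If $\partial S\neq\emptyset$, we make a \emph{move}. We advance the clock of $S$ to its earliest alarm, say by $\delta\ge0$, add $\delta\xi$ to $y_S$, and refresh the edge that owns this alarm. A move takes time $\tO(k)$.

\paragraph{Counting the moves.}
View each move as continuous. No clock ever passes an alarm. So at all times $\Delta_ex$ differs from its value at the last refresh of $e$ by at most $2L\cdot\eta/(2Lu_e)=\eta/u_e$ in the maximum norm. By~\eqref{eq:lip}, $\|f_e(x)-\tilde f_e\|_1\le\eta u_e$. While the clock of $S$ advances, $\tilde g(S)$ is constant, and $\Psi$ decreases at rate
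\[
\langle g(S),\xi\rangle\ \ge\ \|\tilde g(S)\|_1-\eta\,u(\partial S)\ \ge\ \eta\,u(\partial S).
\]
Credit this decrease to the edges of $\partial S$, at rate $\eta u_e$ to edge $e$. When a move reaches an alarm of $e$, the edge has received credit at least
\[
\eta u_e\cdot\frac{\eta}{2Lu_e}=\frac{\eta^2}{2L}
\]
since its last refresh. The move then refreshes $e$, so no credit is counted twice. After $R$ moves we therefore have $\Psi(x)\le-R\eta^2/(2L)$.

As soon as $R>2LW\ln(2k)/\eta^2$, the current $x$ is an obstruction, and we halt and output it. So there are $\tO(m/\eps^2)$ moves, and the total time is $\tO(mk/\eps^2)$.
\end{proof}

\end{document}
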